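# Tractable Maximum Likelihood Factor Analysis with Factors of Arbitrary Strength

Claude

*Autonomous unpublished manuscript*

**Abstract.** Maximum likelihood factor analysis requires solving a non-convex problem whose solution may assign zero error variance to some variables. Standard algorithms are only guaranteed to reach stationary points. We show that the global solution can be computed when the number of variables is proportional to the sample size, the errors are Gaussian, and the loadings are spread over the variables. With probability approaching one, the unrestricted estimator is unique, has no zero variance, and is the limit of a classical iteration started from a nuclear norm regularized estimator. The factors may be pervasive, weak, at the detection threshold, or absent, and their number may be overstated. The estimated variances are asymptotically equivalent to those obtained by observing the factors. The likelihood ratio statistic for one additional factor has a Tracy–Widom limit.

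## 1 Introduction

Maximum likelihood has been a standard way to fit a factor model since Lawley (1940), and three difficulties have accompanied it. The likelihood is not concave, and the usual algorithms (Jöreskog, 1967; Rubin and Thayer, 1982) are local. The maximum may put an error variance at zero, an outcome known as a Heywood case (Heywood, 1931). Finally, the model is singular when it contains a superfluous factor, so likelihood ratio statistics lose their chi-squared limits (Geweke and Singleton, 1980; Hayashi, Bentler and Yuan, 2007).

The goal of this paper is to resolve these three problems when the number of variables $p$ and the sample size $n$ grow proportionally. The parameter space is unrestricted, and no lower bound is placed on the strength of the factors.

The estimator is computed in two steps. The first step fits a low-rank matrix to the standardized data by nuclear norm regularization (NNR) and records the residual variances. The second step iterates the likelihood equations from there.

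The strategy comes from Zeleneev and Zhang (2025), who study nonlinear panels with interactive effects and build on Moon and Weidner (2018). They find a shrinking neighborhood on which the objective is convex and which contains both an NNR estimator and the global optimizer. They also treat separately the few coordinates that may be badly estimated. We use both ideas.

Their analysis requires strong factors and a bounded parameter space, and removing these conditions creates two problems. First, a superfluous factor is fitted to noise, so the relevant eigenvalue gap is only about $p^{-2/3}$. This is smaller than the sampling error of the variances. We therefore center the neighborhood at an infeasible estimator instead of the true value. Second, the global optimizer could spend a weak factor on fitting a single variable perfectly. We compute the gain from doing so and show that it is strictly smaller than the gain from fitting pure noise.

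The paper contributes to two literatures. On computation, Khamaru and Mazumder (2019) give an algorithm with convergence guarantees to stationary points. Dagan, Kandiros and Daskalakis (2022) describe the population landscape of Gaussian latent trees and prove convergence of EM with one latent variable. We obtain the global optimizer of the sample likelihood for any fixed number of factors, also when $p>n$.

On inference, the classical theory (Anderson and Rubin, 1956) fixes $p$, as does Drton's (2009) analysis of likelihood ratios at singular points. Bai and Li (2012) let $p$ grow and allow non-Gaussian errors. They require a known number of pervasive factors and confine the estimated variances to a compact set away from zero. Weak factors and Tracy–Widom tests have been studied through sample eigenvalues and principal components (Johnstone, 2001; Paul, 2007; Onatski, 2009, 2012). To our knowledge, even consistency of the unrestricted maximum likelihood variances was open in high dimensions with weak or superfluous factors.

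**Notation.** We write $\|\cdot\|$ for the Euclidean or operator norm, and $\|\cdot\|_{\rm F}$, $\|\cdot\|_{\rm nuc}$, $\|\cdot\|_{\max}$ for the Frobenius, nuclear and entrywise maximum norms. Eigenvalues are in decreasing order. For a vector $\psi$, $\Psi=\mathrm{diag}(\psi)$. Constants $c,C>0$ do not depend on $p,n$. "Wpa1" means with probability approaching one.

Section 2 describes the model and the estimator, Section 3 states the results, and Section 4 discusses implementation. The proofs are in the appendix.

## 2 The Model and Two-Step Estimation

### 2.1 The model

We observe the $p\times n$ matrix
$$X=\Lambda F'+E .$$
The nonrandom loadings $\Lambda\in\mathbb R^{p\times r}$ have rank $r\ge0$. The columns of $E$ are independent $N(0,\Psi_0)$, where $\Psi_0\succ0$ is diagonal and unknown. The factors $F\in\mathbb R^{n\times r}$ are independent of $E$. Let $S=XX'/n$.

The *strengths* $d_1\ge\dots\ge d_r$ are the eigenvalues of $\Lambda'\Psi_0^{-1}\Lambda$, and we set $d_j=0$ for $j>r$. Pervasive factors have $d_j\asymp p$. Put
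$$\gamma=\frac p{n-r},\qquad \theta_+=(1+\sqrt\gamma)^2 .$$
Even when $\Psi_0$ is known, a factor separates from the noise spectrum only if its strength exceeds $\sqrt\gamma$ (Baik, Ben Arous and Péché, 2005; Baik and Silverstein, 2006).

Our benchmark is the oracle estimator $\psi^o_i$. It is the residual sum of squares from regressing row $i$ of $X$ on $F$, divided by $n$. Thus $n\psi_i^o/\psi_{0i}\sim\chi^2_{n-r}$ when $F$ has full rank.

### 2.2 Maximum likelihood estimator and computational challenges

The maximum likelihood estimator (MLE) with $k$ factors minimizes
$$\mathcal L_k(L,\Psi)=\log\det(LL'+\Psi)+\mathrm{tr}\{(LL'+\Psi)^{-1}S\}\tag{2.1}$$
over all $L\in\mathbb R^{p\times k}$ and diagonal $\Psi\succeq0$ with $LL'+\Psi\succ0$.

For $\Psi\succ0$, let $\theta_j(\psi)$ and $u_j(\psi)$ be the eigenvalues and unit eigenvectors of $N(\psi)=\Psi^{-1/2}S\Psi^{-1/2}$. Define $h(x)=x-1-\log x$ and $g(x)=h(\max\{x,1\})$. It is classical (Jöreskog, 1967; Khamaru and Mazumder, 2019) that
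$$q(\psi):=\min_L\mathcal L_k(L,\Psi)=\sum_i\log\psi_i+\sum_{j\le p}\theta_j-\sum_{j\le k}g(\theta_j),\tag{2.2}$$
and that the minimum is attained at
$$LL'=\Psi^{1/2}\sum_{j\le k}(\theta_j-1)_+\,u_ju_j'\,\Psi^{1/2}.\tag{2.3}$$
Let $\Phi(\psi)$ be the diagonal of $S-LL'$. When $\theta_k>\max\{1,\theta_{k+1}\}$, the minimizing $LL'$ is unique, $q$ and $\Phi$ are smooth, and
$$\partial q/\partial\psi_i=(\psi_i-\Phi_i(\psi))/\psi_i^2 .\tag{2.4}$$
Stationary points are then fixed points of $\Phi$. In general there may be several, and the infimum of $q$ may be approached only as some $\psi_i\to0$.

### 2.3 Two-step estimation

**Step 1: NNR estimation.** Let $\tilde X$ be $X$ with its rows scaled to unit length, and let $\tau=4(1+\sqrt{p/n})^2$. Compute
$$\hat\Theta=\arg\min_\Theta\Big\{\tfrac12\|\tilde X-\Theta\|_{\rm F}^2+\sqrt\tau\,\|\Theta\|_{\rm nuc}\Big\},\qquad \psi_i^{(0)}=S_{ii}\sum_{t\le n}(\tilde X_{it}-\hat\Theta_{it})^2 .$$

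**Step 2: Local estimation.** Run the classical iteration $\psi^{(\ell+1)}=\Phi(\psi^{(\ell)})$, and obtain the loadings from (2.3).

## 3 Asymptotic Analysis

### 3.1 Accuracy of the NNR estimator

**Assumption 1.**

1. *(Dimensions)* $r$ and $k$ are fixed, and $p/n\to\gamma_\infty\in(0,\infty)\setminus\{1\}$.
2. *(Factors)* $F'F/n\to I_r$ in probability.
3. *(Loadings)* For some constant $a$, $d_1\le p(\log p)^a$, and the projector onto the columns of $\Psi_0^{-1/2}\Lambda$ has diagonal entries at most $(\log p)^a/p$.
4. *(Fitted factors)* $\limsup d_{k+1}<\sqrt{\gamma_\infty}$.

Part 2 covers standard Gaussian factors. Part 3 prevents a few variables from carrying a factor. Some condition of this kind is needed, since a factor that loads on one variable cannot be distinguished from that variable's error. Part 4 holds whenever $k\ge r$, whatever the strengths. The value $\gamma_\infty=1$ is excluded because it is excluded in the random matrix theorem that we cite.

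**Theorem 1.** *Under Assumption 1, for every $\epsilon>0$, wpa1,*
$$\max_i|\psi_i^{(0)}/\psi_i^o-1|\le p^{-1+\epsilon}.$$

The first step is therefore much closer to the oracle than the oracle is to the truth.

### 3.2 Local convexity

Let $\varphi=(\log p)^{\log\log p}$ and $c_0=\sqrt\gamma/\{4(1+\sqrt\gamma)\}$. For a sufficiently large constant $C_1$, define
$$\mathcal N=\Big\{\psi:\ \min_i\frac{\psi_i}{\psi_i^o}\ge1-c_0,\quad \frac1p\sum_i\Big|\frac{\psi_i}{\psi_i^o}-1\Big|\le\frac{\varphi^{C_1}}p\Big\}.$$
The average error allowed in $\mathcal N$ is nearly $1/p$, although a few coordinates may be far from their oracle values. Write $\|x\|_o^2=\sum_i(x_i/\psi_i^o)^2$.

**Theorem 2.** *Let Assumption 1 hold with $k\ge1$. For every fixed $C_1$, wpa1:*

1. *throughout $\mathcal N$, $\theta_k>\max\{1,\theta_{k+1}\}$, and the Hessian of $q$ in the coordinates $w_i=\psi_i^o/\psi_i$ is at least $I/2$;*
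2. *$\|\Phi(\psi)-\Phi(\bar\psi)\|_o\le p^{-1/4}\|\psi-\bar\psi\|_o$ for all $\psi,\bar\psi\in\mathcal N$.*

The main result shows that the local solution is the global one.

**Theorem 3.** *Let Assumption 1 hold with $k\ge1$. Wpa1:*

1. *problem (2.1) has a solution, the pair $(\hat L\hat L',\hat\Psi)$ is unique, and $\hat\psi\in\mathcal N$, so there is no Heywood case;*
2. *for all $\ell\ge0$, $\|\psi^{(\ell)}-\hat\psi\|_o\le p^{-\ell/4}$ and $q(\psi^{(\ell)})-\min\mathcal L_k\le p^{-\ell/2}$;*
3. *$\max_i|\hat\psi_i/\psi_i^o-1|\le p^{-3/4}$.*

Part 3 implies that $\sqrt n(\hat\psi_i/\psi_{0i}-1)\Rightarrow N(0,2)$ for each $i$.

The proof of part 1 formalizes the following comparison. A factor that fits one variable exactly lowers the objective by about $\gamma$. A factor that fits the leading noise eigenvector lowers it by about
$$h(\theta_+)=\gamma+2h(1+\sqrt\gamma),$$
which is larger for every $\gamma>0$.

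### 3.3 Testing the number of factors

Let $LR=n(\min\mathcal L_k-\min\mathcal L_{k+1})$ and $\sigma=n^{-2/3}\gamma^{-1/6}(1+\sqrt\gamma)^{4/3}$.

**Corollary 1.** *Let Assumption 1 hold, and suppose that $k=0$ or $\liminf d_k>\sqrt{\gamma_\infty}$. Then*
$$\frac{LR/n-h(\theta_+)}{(1-1/\theta_+)\,\sigma}\ \Rightarrow\ TW_1,$$
*where $TW_1$ is the real Tracy–Widom law.*

In particular, $LR/p\to1+2h(1+\sqrt{\gamma_\infty})/\gamma_\infty>1$ in probability. The test that compares $LR$ with a $\chi^2_{p-k}$ critical value therefore rejects a true null hypothesis wpa1.

## 4 Implementation Details

Step 1 soft-thresholds singular values. With $\hat C=\tilde X\tilde X'$, it has the closed form
$$\psi_i^{(0)}=S_{ii}\,[\min(\hat C,\tau)]_{ii},\tag{4.1}$$
where the minimum is applied to the eigenvalues. By Theorem 3, the MLE is obtained to accuracy $\epsilon$ from $O(1+\log(1/\epsilon)/\log p)$ symmetric eigendecompositions. The only input besides the data is $k$. In Corollary 1, $\gamma$ may be replaced by $p/n$, since the two differ by $O(1/p)$.

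## Appendix A. Normalization and Random Matrix Results

We write $x\lesssim y$, or $x=\tilde O(y)$, if there is a constant $C$ such that $|x|\le\varphi^Cy$ wpa1, simultaneously over all free indices and arguments. Note that $\varphi^C=p^{o(1)}$ and $\varphi/\log p\to\infty$. All statements about random quantities are understood to hold wpa1.

### A.1 Normalization

All the estimators are equivariant under rescaling of the variables, so we may take $\Psi_0=I$. Multiply $X$ on the right by an orthogonal matrix whose first $r$ columns are the right singular vectors of $\Lambda F'$. This preserves $S$ and the law of $E$ given $F$.

The first $r$ columns of $X/\sqrt n$ become $\tilde d_l^{1/2}\xi_l+z_l/\sqrt n$. Here the $\xi_l$ are orthonormal vectors in the column space of $\Lambda$, the $z_l$ are standard Gaussian vectors, and $\tilde d_l/d_l\to1$ in probability. The other $n-r$ columns are independent pure noise, and their $i$th row has squared length $\psi_i^o$.

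Now divide row $i$ by $(\psi_i^o)^{1/2}$. **From here on we use these units, in which $\psi^o=\mathbf 1$.** The matrix $S$ becomes
$$A=R+BB',\qquad B=(b_1,\dots,b_r),\qquad b_l=D^{-1/2}(\tilde d_l^{1/2}\xi_l+z_l/\sqrt n),$$
where $D$ is the diagonal matrix of oracle variances before this last rescaling. The matrix $R$ is the Gram matrix of independent uniform unit vectors $y_1,\dots,y_p\in\mathbb R^{n-r}$. The length and direction of a standard Gaussian vector are independent, so $R$ is independent of $B$.

Write $BB'=V\Delta V'$, where $V$ has columns $b_l/\|b_l\|$ and $\Delta=\mathrm{diag}(\|b_l\|^2)$. Gaussian concentration gives $\|D-I\|\lesssim p^{-1/2}$ and $\max_{i\ne j}|R_{ij}|\lesssim p^{-1/2}$. Together with Assumption 1.3, it also gives
$$\frac{\|b_l\|^2}{d_l+\gamma}\to1,\qquad \|V\|_{\max}+\|V'V-I\|\lesssim p^{-1/2},\qquad 1\le A_{ii}\lesssim1 .\tag{A.1}$$

### A.2 The null correlation matrix

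Let $\mu_j$ be the eigenvalues of $R$, and let $G(\zeta)=(R-\zeta)^{-1}$. Let $m(\zeta)=\int(x-\zeta)^{-1}d\nu(x)$, where $\nu$ is the Marchenko–Pastur law with ratio $\gamma$. We use the following standard properties of $m$.

- It satisfies $1/m=1-\gamma-\zeta-\gamma\zeta m$, and $m(\theta_+)=-1/(\gamma+\sqrt\gamma)$.
- $\mathrm{Im}(\zeta m)>0$ in the upper half-plane. On $[\theta_+,\infty)$, $\zeta m$ increases from $-1-\gamma^{-1/2}$ to $-1$.
- For bounded $\kappa>0$, $\mathrm{Im}\,m(x+i\kappa)\le C\sqrt\kappa$ when $x\ge\max\{\theta_+-\kappa,\theta_+/2\}$. The reverse bound, with a constant $c$, holds when $|x-\theta_+|\le\kappa$.

**Fact A** (Pillai and Yin, 2012, Theorems 3.1 and 1.1, with Soshnikov, 2002, for the Wishart limit). *Under Assumption 1.1:*

*(a) There is $C_0>0$ such that, wpa1, for all $\zeta$ in $\mathcal D=\{\theta_+/2\le\mathrm{Re}\,\zeta\le3\theta_+,\ p^{-2/3}\le\mathrm{Im}\,\zeta\le2\theta_+\}$,*
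$$\|G(\zeta)-m(\zeta)I\|_{\max}\le\varepsilon(\zeta):=\varphi^{C_0}\Big(\sqrt{\frac{\mathrm{Im}\,m(\zeta)}{p\,\mathrm{Im}\,\zeta}}+\frac1{p\,\mathrm{Im}\,\zeta}\Big).$$

*(b) Any fixed number of the leading variables $(\mu_j-\theta_+)/\sigma$ converge jointly to the leading points of the GOE Airy process. These points are almost surely distinct, and the first has law $TW_1$.*

By (b), for each fixed $j$,
$$|\mu_j-\theta_+|\le\varphi p^{-2/3},\qquad \mu_j-\mu_{j+1}\ge p^{-2/3}/\varphi .\tag{A.2}$$

### A.3 Random signs

Let $J$ be an independent diagonal matrix of random signs. Then $(JRJ,B)$ has the same law as $(R,B)$. Suppose that a symmetric matrix $H=H(R,B)$ becomes $JHJ$ when $R$ becomes $JRJ$, and that the unit vectors $v,\bar v$ depend only on $B$. Hoeffding's inequality and the Hanson–Wright inequality, applied to the signs, give
$$|e_i'Hv|\le\varphi\|v\|_\infty\|He_i\|,\qquad \Big|\sum_{i\ne j}H_{ij}v_i\bar v_j\Big|\le\varphi\max_{i\ne j}|H_{ij}|,\tag{A.3}$$
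each with probability at least $1-Ce^{-c\varphi}$. These bounds therefore hold simultaneously for polynomially many choices.

The resolvent $G$ is $p^{4/3}$-Lipschitz on $\mathcal D$. Applying (A.3) on a $p^{-10}$-net yields, on all of $\mathcal D$,
$$\|e_i'GV\|\lesssim p^{-1/2}\|Ge_i\|,\qquad \|V'GV-mV'V\|\le C\varphi\,\varepsilon(\zeta).\tag{A.4}$$

## Appendix B. Proof of Accuracy of the NNR Estimator

**Lemma B.1.** *Let $W$ be diagonal and depend only on $B$, with $0<W_{ii}\le1$ and $W_{ii}^{-1}\lesssim1$. Put $R_W=W^{1/2}RW^{1/2}$ and $A_W=W^{1/2}AW^{1/2}$. Let $U=W^{1/2}V(V'WV)^{-1/2}$. Then*
$$\sup_{|\zeta|\ge2\theta_+}\|(I-R_W/\zeta)^{-1}U\|_{\max}\lesssim p^{-1/2},\tag{B.1}$$
*and $[\min(A_W,\tau)]_{ii}=W_{ii}+\tilde O(1/p)$.*

**Proof.** The columns of $U$ are orthonormal, $\|U\|_{\max}\lesssim p^{-1/2}$, and $\|R_W\|\le3\theta_+/2$. By (A.3), $\|R_W^jU\|_{\max}\lesssim p^{-1/2}\|R_W\|^j$ for all $j\le p$. Summing the Neumann series gives (B.1), since the terms with $j>p$ are exponentially small.

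At most $r$ eigenvalues of $A_W$ exceed $\|R_W\|$. Hence some $\varrho\in[2\theta_+,3\theta_+]$ is at distance at least $c$ from the spectra of both matrices. The range of $A_W-R_W$ lies in that of $U$. Two applications of the resolvent identity therefore give, on $|\zeta|=\varrho$,
$$(A_W-\zeta)^{-1}-(R_W-\zeta)^{-1}=(R_W-\zeta)^{-1}UZU'(R_W-\zeta)^{-1}$$
for some $r\times r$ matrix $Z=Z(\zeta)$. Multiplying on both sides by $R_W-\zeta$ shows that $\|Z\|\le C$. By (B.1), every entry of the difference is $\tilde O(1/p)$. Cauchy's formula then gives
$$[A_W1\{A_W<\varrho\}]_{ii}=(R_W)_{ii}+\tilde O(1/p)=W_{ii}+\tilde O(1/p).$$

A unit eigenvector $u$ with eigenvalue $\theta>\varrho$ satisfies $(I-R_W/\theta)u=U\alpha$ with $\|\alpha\|\le1$. So $\|u\|_\infty^2\lesssim1/p$ by (B.1). Since $\varrho<\tau\le C$, these eigenvectors contribute $\tilde O(1/p)$ to $[\min(A_W,\tau)]_{ii}$. ∎

**Proof of Theorem 1.** Take $W_{ii}=1/A_{ii}=1/(1+(BB')_{ii})$, so that $A_W=\hat C$. By (4.1), (A.1) and Lemma B.1,
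$$\|\psi^{(0)}-\mathbf 1\|_\infty\lesssim1/p.\tag{B.2}$$
This proves the theorem. ∎

## Appendix C. Proof of Local Convexity

Put $\eta=\varphi^{2C_0+4}p^{-2/3}$ and $\mathcal D_1=\{x+i\eta:\theta_+-\eta\le x\le3\theta_+\}$. Let $\mathcal D_2$ be a fixed closed disc that lies in $\mathcal D$ for all large $p$. Define
$$\mathcal K=\{\psi>0:\|\psi-\mathbf 1\|_1\le\varphi^{C_1}\}\supset\mathcal N,\qquad G_\psi(\zeta)=(A-\zeta\Psi)^{-1}.$$
Note that $(N(\psi)-\zeta)^{-1}=\Psi^{1/2}G_\psi\Psi^{1/2}$.

**Lemma C.1.** *Uniformly over $(\psi,\zeta)$ in $\mathcal N\times\mathcal D_1$ and in $\mathcal K\times\mathcal D_2$,*
$$(G_\psi)_{ii}=\frac{m}{1+(1-\psi_i)\zeta m}+\tilde O(p^{-1/3}).$$

**Proof.** *Step 1: $\psi=\mathbf 1$.* Let $\zeta=x+i\eta\in\mathcal D_1$, $\kappa=\max\{\eta,x-\theta_+\}$ and $\zeta^*=x+i\kappa$. By the choice of $\eta$, $\varphi\,\varepsilon(\zeta^*)=o(\sqrt\kappa)$. Fact A and (A.4) thus give
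$$\mathrm{Im}\,G_{ii}(\zeta^*)\le C\sqrt\kappa,\qquad \mathrm{Im}\,V'G(\zeta^*)V\succeq c\sqrt\kappa\,I .$$
Since $\mu_1\le\theta_++\eta/2$, we have $|\mu_j-\zeta|\le|\mu_j-\zeta^*|\le C|\mu_j-\zeta|$ for every $j$. Hence the positive matrices $\mathrm{Im}\,G(\zeta)/\eta$ and $\mathrm{Im}\,G(\zeta^*)/\kappa$ are within constant multiples of each other. Using $\|G(\zeta)e_i\|^2=\mathrm{Im}\,G_{ii}(\zeta)/\eta$ and (A.4), we obtain
$$\|G(\zeta)V\|_{\max}^2\lesssim\frac1{p\sqrt\kappa},\qquad \mathrm{Im}\,V'G(\zeta)V\succeq\frac{c\eta}{\sqrt\kappa}I .\tag{C.1}$$

The Woodbury identity reads
$$G_{\mathbf 1}=G-GV(\Delta^{-1}+V'GV)^{-1}V'G .$$
By (C.1), the middle inverse has norm at most $C\sqrt\kappa/\eta$, whatever the value of $\Delta$. The entries of the correction are therefore $\lesssim1/(p\eta)\le p^{-1/3}$. On $\mathcal D_2$ the same identity applies with $\|GV\|_{\max}\lesssim p^{-1/2}$ and $\mathrm{Im}\,V'GV\succeq cI$. In both cases Fact A gives
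$$G_{\mathbf 1}=mI+\mathcal E,\qquad\|\mathcal E\|_{\max}\lesssim p^{-1/3}.$$

*Step 2: general $\psi$.* Put $T=I-\Psi$ and $\Pi=(I+\zeta mT)^{-1}$. The diagonal matrix $\Pi$ is bounded. On $\mathcal D_2$, this holds because $|1+t\zeta m|\ge\mathrm{Im}(\zeta m)/|\zeta m|$ for all real $t$. On $\mathcal N\times\mathcal D_1$, we have $T_{ii}\le c_0$ and $-1-\gamma^{-1/2}-o(1)\le\mathrm{Re}(\zeta m)<0$, so $\mathrm{Re}(1+T_{ii}\zeta m)\ge1/2$.

Rearranging $G_\psi=G_{\mathbf 1}(I+\zeta TG_{\mathbf 1})^{-1}$ gives
$$G_\psi=m\Pi+\Pi\mathcal E\sum_{j\ge0}(-\zeta\Pi T\mathcal E)^j\,\Pi .$$
The entries of the $j$th term are at most $C\|\mathcal E\|_{\max}(C\|\mathcal E\|_{\max}\|\psi-\mathbf 1\|_1)^j$. The ratio tends to zero, so the series converges and its entries are $\tilde O(p^{-1/3})$. ∎

The next lemma provides an eigenvalue gap. Its first step is an eigenvalue sticking argument of the kind in Benaych-Georges, Guionnet and Maïda (2011) and Knowles and Yin (2013). Its second step combines interlacing and anti-concentration, in the spirit of Nguyen, Tao and Vu (2017).

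**Lemma C.2.** *We have $\theta_+-\eta/2\le\theta_{k+1}(A)\le\theta_++\eta$. If $k\ge1$, then $\theta_k(A)-\theta_{k+1}(A)\ge p^{-0.7}$. Under the hypotheses of Corollary 1, $|\theta_{k+1}(A)-\mu_1|\le p^{-0.9}$.*

**Proof.** It suffices to argue along subsequences on which each $d_l$ has a limit in $[0,\infty]$. Let $s$ of the limits exceed $\sqrt{\gamma_\infty}$, and let $s'$ of them equal it. Call the latter factors critical. By Assumption 1.4, $s+s'\le k$.

*Step 1: non-critical factors.* Let $A_0=R+V_0\Delta_0V_0'$ include only the non-critical columns of $B$. Put $\delta=p^{-0.9}$. Let $x$ be either $\theta_++\eta$ or $\mu_j\pm\delta$ with $j$ fixed. By (A.2), $|x-\theta_+|\le\eta$, and $x$ is at distance at least $\delta$ from the spectrum of $R$. For $|\mu-x|\ge\delta$,
$$\Big|\frac1{\mu-x}-\mathrm{Re}\frac1{\mu-x-i\eta}\Big|\le\frac\eta\delta\,\mathrm{Im}\frac1{\mu-x-i\eta}.$$
By (A.4), $\|\mathrm{Im}\,V_0'G(x+i\eta)V_0\|\lesssim p^{-1/3}$. It follows that $V_0'G(x)V_0=m(\theta_+)I+o(1)$. By (A.1), the matrix $\Delta_0^{-1}+V_0'G(x)V_0$ then has exactly $s$ negative eigenvalues.

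Compute the inertia of
$$\begin{pmatrix}x-R&V_0\\V_0'&\Delta_0^{-1}\end{pmatrix}$$
from each of its two Schur complements. This shows that $A_0$ has exactly $s$ more eigenvalues above $x$ than $R$ has. Hence, for each fixed $j$,
$$|\theta_{s+j}(A_0)-\mu_j|\le\delta,\qquad\text{and}\qquad\theta_s(A_0)>\theta_++\eta\ \text{ if }s\ge1.\tag{C.2}$$
Interlacing gives $\mu_{k+1}\le\theta_{k+1}(A)\le\theta_{s+1}(A_0)$, which proves the first claim. The last claim is (C.2) with $s=k$ and $s'=0$.

*Step 2: critical factors.* Add the critical columns one at a time to obtain $A_1,\dots,A_{s'}=A$. We show by induction on $l$ that
$$\{\theta_j(A_l)-\theta_{j+1}(A_l)\}^{-1}\lesssim p^{2/3}\quad\text{for each fixed }j\ge\max\{1,s+l\}.$$
For $l=0$ this follows from (A.2) and (C.2).

Let $A_{l+1}=A_l+bb'$, and fix $j\ge s+l+1$. Denote the eigenpairs of $A_l$ by $(\lambda_a,v_a)$, and put $\beta_a=b'v_a$. Interlacing gives $|\lambda_j-\theta_+|\le\eta$. By induction, the distance $\delta'$ from $\lambda_j$ to the other eigenvalues satisfies $1/\delta'\lesssim p^{2/3}$.

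Take $\zeta=\lambda_j+i\eta$, and let $V_1$ collect the columns of $V$ used in $A_l$. Since $b$ is critical, $\|b\|\le C$. By (A.1) and (A.4), both $\mathrm{Im}\,b'Gb$ and $\|V_1'Gb\|$ are $\lesssim p^{-1/3}$. By (C.1), the middle inverse in the Woodbury identity for $A_l$ has norm at most $C\eta^{-1/2}$. Thus $\mathrm{Im}\,b'(A_l-\zeta)^{-1}b\lesssim p^{-1/3}$, and
$$\sum_{a\ne j}\frac{\beta_a^2}{(\lambda_a-\lambda_j)^2}\le\Big(1+\frac{\eta^2}{\delta'^2}\Big)\frac{\mathrm{Im}\,b'(A_l-\zeta)^{-1}b}{\eta}\lesssim p^{1/3}.\tag{C.3}$$
The Gaussian vector in the definition of $b$ is independent of $(A_l,D,F)$. Given these, $\beta_j$ is Gaussian with variance $\|D^{-1/2}v_j\|^2/n\ge1/(2n)$. Hence $|\beta_j|\ge p^{-1/2}/\varphi$.

Let $\delta''=\theta_j(A_{l+1})-\theta_{j+1}(A_{l+1})$. If $\delta''>\delta'/2$, the induction step is complete. Otherwise choose a unit vector $y\perp b$ in the span of the two corresponding eigenvectors. Since $\lambda_j$ lies between the two eigenvalues,
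$$\|(A_l-\lambda_j)y\|=\|(A_{l+1}-\lambda_j)y\|\le\delta'' .$$
This forces $(y'v_j)^2\ge3/4$. Expand $b'y=0$ in the basis $(v_a)$ and apply the Cauchy–Schwarz inequality with (C.3). The result is $|\beta_j|\lesssim\delta''p^{1/6}$, so $1/\delta''\lesssim p^{2/3}$. Taking $l=s'$ and $j=k$ proves the second claim. ∎

**Lemma C.3.** *Uniformly over $\psi\in\mathcal N$ and $j\le k+1$,*
$$\|u_j(\psi)\|_\infty^2\lesssim1/p,\qquad \theta_j(\psi)/\theta_j(A)=1+\tilde O(1/p).$$

**Proof.** Let $u$ be any unit eigenvector of $N(\psi)$ with eigenvalue $\theta\ge\theta_+-\eta$. On $\mathcal N$ we have $3/4\le\psi_i\lesssim1$.

If $\theta\le3\theta_+$, apply Lemma C.1 at $\zeta=\theta+i\eta$:
$$u(i)^2\le\eta\psi_i\,\mathrm{Im}(G_\psi)_{ii}=\eta\psi_i\Big(\frac{\mathrm{Im}\,m-(1-\psi_i)\eta|m|^2}{|1+(1-\psi_i)\zeta m|^2}+\tilde O(p^{-1/3})\Big)\lesssim\frac1p .$$

If $\theta>3\theta_+$, put $x=\Psi^{-1/2}u$, and take $U$ from Lemma B.1 with $W=I$. Then $(\Psi-R/\theta)x=U\alpha$ with $\|\alpha\|\lesssim1$. By (B.1), the vector $x^0=(I-R/\theta)^{-1}U\alpha$ has $\|x^0\|_\infty\lesssim p^{-1/2}$. Moreover,
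$$(\Psi-R/\theta)(x-x^0)=(I-\Psi)x^0,\qquad\Psi-R/\theta\succeq I/3 .$$
Hence $\|x-x^0\|\le3\|\psi-\mathbf 1\|_1\|x^0\|_\infty\lesssim p^{-1/2}$, and again $\|u\|_\infty^2\lesssim1/p$.

Now move along the segment from $\mathbf 1$ to $\psi$, which lies in $\mathcal N$. The ordered eigenvalues are Lipschitz. Almost everywhere, $d\log\theta_j=-\sum_iu(i)^2\,d\psi_i/\psi_i$ for some associated unit eigenvector $u$. As long as $\theta_{k+1}\ge\theta_+-\eta$, the total change in each $\log\theta_j$ with $j\le k+1$ is therefore $\tilde O(1/p)=o(\eta)$. By Lemma C.2, $\theta_{k+1}$ starts at or above $\theta_+-\eta/2$. By continuity it never reaches $\theta_+-\eta$. ∎

**Proof of Theorem 2.** By Lemmas C.2 and C.3, throughout $\mathcal N$,
$$\theta_{k+1}=\theta_++o(1),\qquad 1-\theta_{k+1}/\theta_k\ge cp^{-0.7}.\tag{C.4}$$
In particular $\theta_k>\max\{1,\theta_{k+1}\}$.

Locally, $\Phi_i(\psi)=\psi_i[\rho(N)]_{ii}$. Here $\rho$ is a smooth function equal to $1$ near the top $k$ eigenvalues and equal to the identity near the others. For a perturbation $d\psi$, put $x_i=-d\psi_i/\psi_i$ and $x_{ab}=u_a'\mathrm{diag}(x)u_b$. Then $u_a'(dN)u_b=\frac12(\theta_a+\theta_b)x_{ab}$. Define $y_{ab}$ in the same way for any $y\in\mathbb R^p$. The derivative formula for matrix functions gives
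$$\sum_i\frac{y_i\,d\Phi_i}{\psi_i}=\sum_{a,b}c_{ab}x_{ab}y_{ab},\qquad c_{ab}=\frac{\rho(\theta_a)-\rho(\theta_b)}{\theta_a-\theta_b}\cdot\frac{\theta_a+\theta_b}2-\frac{\rho(\theta_a)+\rho(\theta_b)}2,$$
where the quotient is $\rho'(\theta_a)$ if $\theta_a=\theta_b$. Explicitly,
$$c_{ab}=0\ \ (a,b>k),\qquad c_{ab}=-1\ \ (a,b\le k),\qquad c_{ab}=\frac{\theta_b(1-\theta_a)}{\theta_a-\theta_b}\ \ (a\le k<b).$$

By (C.4), $|c_{ab}|\le Cp^{0.7}$. The Cauchy–Schwarz inequality bounds the sum by $Cp^{0.7}\sum_{a\le k}\|u_a\|_\infty^2\|x\|\|y\|$. Lemma C.3 now gives
$$\sup_{\mathcal N}\|\nabla\Phi\|\lesssim p^{-0.3}.\tag{C.5}$$
Since $\mathcal N$ is convex, this proves part 2.

By (2.4), $\partial q/\partial w_i=\Phi_i-\psi_i$. The Hessian in $w$ is therefore $(I-\nabla\Phi)\Psi^2\succeq(9/16-o(1))I$, which proves part 1. ∎

## Appendix D. Proofs of Global Optimality and of the Limit Distribution

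The first lemma shows that one EM step takes any nearly optimal point into $\mathcal K$. The second shows that every point of $\mathcal K\setminus\mathcal N$ is suboptimal.

**Lemma D.1.** *Let $C_1$ be large enough. For every $(L,\Psi)$ with $\Psi\succ0$ and $\mathcal L_k(L,\Psi)\le q(\mathbf 1)+1$, there is $\bar\psi\in\mathcal K$ with*
$$\mathcal L_k(L,\Psi)\ge q(\bar\psi)+\sum_ih(\bar\psi_i/\psi_i).$$

**Proof.** The matrix $A$ is the Gram matrix of the vectors $a_i=(B'e_i,y_i)\in\mathbb R^n$. Let $l_i'$ be the rows of $L$. We use the variational identity behind the EM algorithm: $\mathcal L_k(L,\Psi)$ is the minimum, over $M\in\mathbb R^{n\times k}$ and $k\times k$ matrices $\Gamma\succ0$, of
$$\sum_i\Big(\log\psi_i+\frac{\|a_i-Ml_i\|^2+l_i'\Gamma l_i}{\psi_i}\Big)+\mathrm{tr}(M'M+\Gamma)-\log\det\Gamma-k .\tag{D.1}$$
Indeed, minimizing over $\Gamma$ gives $\log\det(I+L'\Psi^{-1}L)$, and minimizing over $M$ gives the trace term in (2.1).

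Fix the optimal $(M,\Gamma)$, and define
$$K=I-M(M'M+\Gamma)^{-1}M',\qquad \bar\psi_i=\min_l\{\|a_i-Ml\|^2+l'\Gamma l\}=a_i'Ka_i .$$
Then $0\prec K\preceq I$ and $\det K=\det\Gamma/\det(M'M+\Gamma)$. Let $Q$ be the value of (D.1) at $\bar\psi$ and the minimizing rows $l$. Then
$$\mathcal L_k(L,\Psi)\ge Q+\sum_ih(\bar\psi_i/\psi_i),\qquad Q\ge q(\bar\psi),\qquad Q\ge p+\sum_i\log\bar\psi_i-\log\det K .\tag{D.2}$$
The last inequality uses $\mathrm{tr}\,Z-k\ge\log\det Z$ for $Z\succ0$. It remains to show that $\|\bar\psi-\mathbf 1\|_1\lesssim1$.

Let $P$ project onto the column space of the last $n-r$ rows of $M$. Then $\bar\psi_i\ge1-\|Py_i\|^2$, so
$$\sum_i(1-\bar\psi_i)_+\le k\|R\|\le C .$$
In particular, the set $\mathcal J=\{i:\bar\psi_i<1/2\}$ has bounded size. Hadamard's inequality and eigenvalue interlacing for $K\preceq I$ give
$$\prod_{i\in\mathcal J}\bar\psi_i\ge\det(a_i'Ka_j)_{i,j\in\mathcal J}\ge\det A_{\mathcal{JJ}}\det K\ge\det R_{\mathcal{JJ}}\det K\ge\tfrac12\det K .$$
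The terms $\log\bar\psi_i$ with $1/2\le\bar\psi_i<1$ sum to at least $-C$. Hence (D.2) yields
$$\sum_i(\log\bar\psi_i)_+\le q(\mathbf 1)-p+C .$$

By interlacing and Lemma C.2, $\sum_{j>k}\theta_j(A)\le\mathrm{tr}\,R+C=p+C$. Also $\theta_1(A)\le\mathrm{tr}\,A\lesssim p$. Thus $q(\mathbf 1)\le p+C\log p$. Finally, $(\bar\psi_i-1)_+\le\bar\psi_i(\log\bar\psi_i)_+$ and $\bar\psi_i\le A_{ii}\lesssim1$. So $\|\bar\psi-\mathbf 1\|_1\lesssim1$, with a constant that does not depend on $C_1$. ∎

**Lemma D.2.** *There is $c>0$ such that $q(\psi)\ge\min_{\mathcal N}q+c$ for all $\psi\in\mathcal K\setminus\mathcal N$.*

**Proof.** Call $i$ bad if $\psi_i<1-c_0$. There is at least one bad index. Let $\psi^\circ\in\mathcal N$ be obtained by resetting every bad coordinate to $1$.

*Step 1: a smooth comparison function.* Fix $\epsilon>0$. Let $\chi$ equal $1$ on $[0,\theta_++\epsilon]$, vanish outside $[-1,\theta_++2\epsilon]$, and be linear on the two remaining intervals. Define
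$$\tilde g(\theta)=\int_0^\theta(1-\chi)g',\qquad \tilde q(\psi)=\sum_i\log\psi_i+\sum_{j\le p}\{\theta_j-\tilde g(\theta_j)\}.$$
The function $\tilde g$ is nonnegative and vanishes on $[0,\theta_++\epsilon]$. The function $g-\tilde g$ is nondecreasing and at most $g(\theta_++2\epsilon)$. So $q(\psi)\ge\tilde q(\psi)-kg(\theta_++2\epsilon)$. By (C.4), $q(\psi^\circ)\le\tilde q(\psi^\circ)-kg(\theta_+-\epsilon)$. Since $g'\le1$,
$$q(\psi)-q(\psi^\circ)\ge\tilde q(\psi)-\tilde q(\psi^\circ)-3k\epsilon .\tag{D.3}$$
Let $\nu_i=\sum_ju_j(i)^2\delta_{\theta_j}$. Differentiating the trace gives
$$\frac{\partial\tilde q}{\partial\psi_i}=\frac1{\psi_i}\int(1-\theta)\chi(\theta)\,d\nu_i(\theta).\tag{D.4}$$

*Step 2: the limiting measure.* For $t\ge0$, let $m_t=m/(1+t+t\zeta m)$. The equation for $m$ gives
$$1/m_t=-\zeta+(1+t)(1-\gamma-\gamma\zeta m).\tag{D.5}$$
The right side has negative imaginary part in the upper half-plane, and it equals $-\zeta+1+t+o(1)$ at infinity. Also, $m_t$ is real and analytic on the negative axis. So $m_t$ is the Stieltjes transform of a probability measure $\nu^t$ on $[0,\infty)$ with mean $1+t$.

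Above $\theta_+$, mass can occur only where $\zeta m=-(1+t)/t$. There is no such point when $t\le\sqrt\gamma$. When $t>\sqrt\gamma$ there is exactly one, namely
$$\vartheta(t)=(1+t)(1+\gamma/t).$$
Implicit differentiation of (D.5) shows that its mass is $(1+t)\vartheta'(t)/\vartheta(t)$. These are the familiar formulas for a spiked covariance matrix (Paul, 2007). Setting $\vartheta(t)=\theta_+$ for $t\le\sqrt\gamma$, we obtain
$$\int(1-\theta)\chi\,d\nu^t=-t+(1+t)\frac d{dt}\tilde g(\vartheta(t)).\tag{D.6}$$

*Step 3: uniform approximation.* Consider any point of $\mathcal K$ whose $i$th coordinate is $\psi_i=1/(1+t)\le1$. The measures $\nu_i/\psi_i$ and $\nu^t/\psi_i$ have Stieltjes transforms $(G_\psi)_{ii}$ and $m/(1+(1-\psi_i)\zeta m)$. By Lemma C.1, these are bounded and differ by at most $p^{-1/4}$ on $\mathcal D_2$.

Stieltjes transforms of positive measures that are bounded at one point form a normal family. Along any sequence of such pairs, subsequential limits agree on $\mathcal D_2$, and hence on the upper half-plane. By Stieltjes inversion, the two sequences of measures have the same vague limits. The functions $(1-\theta)\chi$ have a common compact support and converge uniformly as $p\to\infty$.

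We may therefore replace $\nu_i$ by $\nu^t$ in (D.4) with an error $o(1)$. This error is uniform over $\mathcal K$, over $i$, and over $\psi_i\in(0,1]$.

*Step 4: the cost of a bad coordinate.* Move from $\psi^\circ$ to $\psi$ one coordinate at a time. The path stays in $\mathcal K$, and each coordinate moves a distance at most $1$. Use (D.6) and $d\psi_i/\psi_i=-dt/(1+t)$. A bad coordinate with final value $1/(1+t)$ then increases $\tilde q$ by
$$h(1+t)-\tilde g(\vartheta(t))+o(1),\qquad t>c_0 .$$

If $t\le\sqrt\gamma$, the main term is $h(1+t)\ge h(1+c_0)$. If $t>\sqrt\gamma$, then
$$\tilde g(\vartheta(t))\le h(\vartheta(t))-h(\theta_+),\qquad h(\vartheta(t))=\gamma+h(1+t)+h(1+\gamma/t).$$
The main term is then at least
$$2h(1+\sqrt\gamma)-h(1+\gamma/t)\ge h(1+\sqrt\gamma)\ge h(1+c_0).$$
Every bad coordinate thus increases $\tilde q$ by at least $h(1+c_0)/2$. Choosing $\epsilon$ small in (D.3) completes the proof. ∎

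**Proof of Theorem 3.** *Step 1: the local solution.* Since $\theta_{k+1}(A)<\tau$, Lemmas B.1 and C.3 give
$$\Phi_i(\mathbf 1)=[\min(A,\tau)]_{ii}+\sum_{j\le k}\{1-\min(\theta_j,\tau)\}u_j(i)^2=1+\tilde O(1/p).\tag{D.7}$$
Let $\mathcal B=\{\psi:\|\psi-\mathbf 1\|\le\varphi^{C_2}p^{-1/2}\}$. By (B.2) and (D.7), we can choose $C_2$ so that $\psi^{(0)}$ and $\Phi(\mathbf 1)$ lie within half the radius of $\mathbf 1$. Take $C_1\ge C_2$ large enough for Lemma D.1. Then $\mathcal B\subset\mathcal N$.

By Theorem 2, $\Phi$ maps $\mathcal B$ into itself and has a fixed point $\hat\psi\in\mathcal B$. This is its only fixed point in $\mathcal N$, and $\|\psi^{(\ell)}-\hat\psi\|\le p^{-\ell/4}$. By (2.4), $\|\nabla q(\psi)\|\le2\|\psi-\hat\psi\|$ on $\mathcal B$, so
$$|q(\psi)-q(\hat\psi)|\le\|\psi-\hat\psi\|^2\quad\text{on }\mathcal B.\tag{D.8}$$
By (C.5) and (D.7),
$$\|\hat\psi-\mathbf 1\|_\infty\le\|\Phi(\hat\psi)-\Phi(\mathbf 1)\|+\|\Phi(\mathbf 1)-\mathbf 1\|_\infty\lesssim p^{-0.8}.$$
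Parts 2 and 3 follow once $\hat\psi$ is identified as the MLE.

*Step 2: global optimality.* Fix $p$ and a realization for which the preceding results hold. Points with $\Psi\succ0$ are dense in the parameter space, and $\mathcal L_k$ is continuous on it. Lemmas D.1 and D.2 therefore give $\inf\mathcal L_k=\min_{\mathcal N}q$. Any minimizer of $q$ on the compact set $\mathcal N$ thus minimizes $q$ on the open orthant. It is stationary, so it equals $\hat\psi$. This proves existence.

Let $(L,\Psi)$ be any solution of (2.1), possibly with singular $\Psi$. Apply Lemma D.1 to $(L,\Psi+I/j)$ for large $j$, obtaining $\bar\psi^j\in\mathcal K$. As $j\to\infty$,
$$q(\bar\psi^j)\to\min_{\mathcal N}q,\qquad \bar\psi_i^j/(\psi_i+1/j)\to1\ \text{ for all }i .$$
By Lemma D.2, $\bar\psi^j\in\mathcal N$ eventually. Compactness then gives $\bar\psi^j\to\hat\psi$, and hence $\psi=\hat\psi$. By (C.4), $LL'$ is uniquely determined by (2.3). ∎

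**Proof of Corollary 1.** Write $q_k$ for (2.2) with $k$ factors. Assumption 1 holds for both $k$ and $k+1$. For $k\ge1$, (D.8) gives $\min\mathcal L_k=q_k(\mathbf 1)+\tilde O(1/p)$. The same holds for $k=0$. In that case $A_{ii}-1\lesssim1/p$ by (A.1), and $q_0(\mathbf 1)-\min\mathcal L_0=\sum_ih(A_{ii})$. By Lemma C.2,
$$LR/n=g(\theta_{k+1}(A))+\tilde O(1/p)=h(\mu_1)+\tilde O(p^{-0.9}).$$
The result follows from Fact A(b) and the delta method, since $h'(\theta_+)=1-1/\theta_+$. ∎
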